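\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\kl}{\operatorname{kl}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Rigidity of circle maps with several breaks]{On rigidity of circle homeomorphisms with several breaks for almost every rotation number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article concerns circle homeomorphisms which are of class $C^{2+\varepsilon}$ outside finitely many break points. We prove that, for an explicit set of rotation numbers of full measure, a conjugacy which matches the break points and their sizes is a $C^1$ diffeomorphism, provided that at most one logarithmic jump of the derivative has the sign of the sum of all jumps. The number of breaks, their sizes and their relative positions are otherwise arbitrary. For typical combinatorics, rigidity was previously known only for a single break and for maps of zero mean nonlinearity. The proof compares two conformal measures of the underlying rotation by means of an entropy functional which is monotone under renormalization.
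\end{abstract}

\maketitle

\section{Introduction}

Circle homeomorphisms with breaks are the \emph{generalized interval exchange transformations} (GIETs) of genus one. They form the first class of GIETs for which one can ask whether the combinatorics of a map, together with the local data at its singularities, determines its geometry.

We begin with the definitions. Let $\T=\R/\Z$ and $\varepsilon>0$. A \emph{circle map with breaks} is an orientation preserving homeomorphism $f$ of $\T$, with \emph{break points} $y_1,\dots,y_d$, which is a $C^{2+\varepsilon}$ diffeomorphism on the closure of each arc between consecutive break points. Its \emph{jumps} and its \emph{total jump} are
\[
\sigma_i:=\log\frac{Df(y_i+)}{Df(y_i-)}\neq0,\qquad s:=\sigma_1+\dots+\sigma_d .
\]
The number $\int_\T D\log Df\,dx=-s$ is called the \emph{mean nonlinearity} of $f$. If the rotation number $\alpha$ of $f$ is irrational, then by Denjoy's theorem there is a homeomorphism $h$ with $h\circ f=R_\alpha\circ h$, where $R_\alpha(x)=x+\alpha$ (see \cite{He}). The \emph{decorated rotation number} of $f$ consists of $\alpha$ and the points $\beta_i:=h(y_i)$, taken up to a common translation.

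An orientation preserving conjugacy $H$ between two circle maps with breaks $f$ and $g$ is a \emph{break-equivalence} if it sends the break points of $f$ onto those of $g$ and preserves the jumps. Every $C^1$ conjugacy has this property. The \emph{rigidity conjecture} asserts the converse under a mild arithmetic condition; see Ghazouani and Khanin \cite[Conjecture~1]{GK}.

This question underlies the work of Berk, Fr\k{a}czek, Kotlewski and Trujillo \cite{BFKT}, which is our starting point. They compute the Hausdorff dimension of the invariant measure, and the H\"older exponents of the linearizing map, for affine interval exchanges of hyperbolic periodic type. These values pass to non-affine maps through a rigidity theorem. An affine model can only exist when $s=0$. For $s\ne0$ and several breaks, it was not known in general whether such quantities are determined by the combinatorics and the jumps at all.

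Let us review what is known about the conjecture. For a single break, rigidity was established for increasingly large sets of rotation numbers by Khanin and Khmelev \cite{KKh} and by Khanin and Teplinsky \cite{KT}. Khanin, Koci\'c and Mazzeo \cite{KKM}, relying on \cite{KK2}, reached a set of full measure. Some arithmetic condition is needed \cite{KK1}, and for typical rotation numbers $C^1$ cannot be replaced by $C^{1+\varepsilon}$ \cite{Ko}. These proofs rest on a detailed study of a two-dimensional family of pairs of M\"obius maps.

For several breaks with $s=0$, the renormalizations approach affine maps. In this case rigidity was proved by Cunha and Smania \cite{CS} for bounded combinatorics, and by Berk and Trujillo \cite{BT} for almost every combinatorics.

For several breaks with $s\neq0$, the renormalizations approach a $2d$-dimensional family of piecewise M\"obius maps, which carries an invariant symplectic form \cite{GK}; see also \cite{Te}. Goncharuk, Gorbovickis and Yampolsky \cite{GGY} recently proved hyperbolicity of renormalization for piecewise analytic maps with bounded type rotation number, bounded geometry and small breaks. To our knowledge, the literature contains no rigidity theorem in this case for a set of combinatorics of positive measure, nor for breaks which are not small.

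Our main result removes both restrictions under a condition on the signs of the jumps. Write $\alpha=[0;a_1,a_2,\dots]$ and consider the condition
\begin{equation}\label{eq:D}\tag{D}
\sum_{i\le n}a_i^{\,p}=O(n)\qquad\text{for some }p>0 .
\end{equation}
By the ergodic theorem for the Gauss map, almost every $\alpha$ satisfies \eqref{eq:D} with $p=1/2$.

\begin{theorem}\label{thm:main}
Let $f$ and $g$ be circle maps with breaks whose rotation number is irrational and satisfies \eqref{eq:D}. Assume that
\begin{equation}\label{eq:sign}
\sigma_i\,s>0\quad\text{for at most one index }i .
\end{equation}
Then every break-equivalence between $f$ and $g$ is a $C^1$ diffeomorphism.
\end{theorem}

There is no condition on the positions $\beta_i$ and no smallness assumption. Condition \eqref{eq:sign} holds whenever $d=1$ or $s=0$, so we obtain a single new proof of almost everywhere rigidity in the two cases treated in \cite{KKM} and \cite{BT}. It also holds for any two breaks of opposite signs, and for every map which is concave, or convex, on the complement of one point. The theorem makes no assertion when two or more jumps have the sign of $s$.

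Since a $C^1$ diffeomorphism is bi-Lipschitz, we obtain the following consequence for the quantities studied in \cite{BFKT}.

\begin{corollary}
Under \eqref{eq:D} and \eqref{eq:sign}, the decorated rotation number and the jumps form a complete invariant of $C^1$ conjugacy. In particular, they determine the Hausdorff dimension of the invariant measure of $f$, and the exponents in $(0,1]$ for which $h$, respectively $h^{-1}$, is H\"older.
\end{corollary}

\begin{remark}
We do not study the dynamics on the M\"obius family. As in \cite{BFKT}, we transport Lebesgue measure to a conformal measure of the rotation. We then compare the two measures coming from $f$ and $g$ by the Kullback--Leibler divergence of their conditional distributions along Rokhlin towers, a quantity used in \cite[Section~9]{BFKT} for a different purpose.

When $s\neq0$, the mass of a tower is proportional to the nonlinearity accumulated along it, so a difference between the two measures feeds back on itself. The key point is an identity showing that, for concave branches, the relative entropy dominates this feedback. Its form was suggested by the mean-field functional of the Mallows model of random permutations (see Starr \cite{St}).
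\end{remark}

\subsection{The structure and outline of the article}
Section~\ref{sec:prelim} contains the basic estimates and the renormalization scheme. In Section~\ref{sec:entropy} we prove the entropy identity in an abstract setting.

In Section~\ref{sec:proof} we attach to the pair $f,g$ a sequence of numbers, which we call the \emph{flux}, and deduce Theorem~\ref{thm:main} from three propositions. They are proved afterwards. Section~\ref{sec:mono} shows that the flux decreases, up to small errors. Section~\ref{sec:coer} shows that its decrements control the distance between the two renormalizations. This is where unbounded partial quotients are dealt with: a large partial quotient $a$ produces intervals whose ratios are exponentially small in $a$, and we need an estimate which loses only a power of $a$. Section~\ref{sec:flux} bounds the flux by the square of the same distance.

Appendix~\ref{sec:app} proves that the nonlinearity equidistributes along towers.

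\section{Preliminaries}\label{sec:prelim}

Throughout, $f$, $g$ and a break-equivalence $H$ are as in Theorem~\ref{thm:main}. The letters $C,c$ denote positive constants which depend only on $f$ and $g$ and may change from line to line. Arcs are closed on the left and open on the right unless indicated otherwise.

Conjugation by $x\mapsto-x$ changes the sign of every jump and replaces $\alpha$ by $1-\alpha$, which still satisfies \eqref{eq:D}. So we assume that $s\ge0$. If $s>0$, then exactly one jump is positive, and we normalize $h$ so that it sends the corresponding break point to $0$.

\subsection{Conformal measures}
Put $\nu:=h_*\Leb$ and let $\phi$ be the right-continuous version of $\log Df\circ h^{-1}$. Then $\nu$ is \emph{$\phi$-conformal}, that is,
\[
\nu(E+\alpha)=\int_Ee^{\phi}\,d\nu\qquad\text{for all Borel sets }E\subset\T .
\]
The derivative of $\phi$ is the signed measure
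\begin{equation}\label{eq:dphi}
d\phi=\kappa-s\nu+\eta\nu,\qquad \kappa:=\sum_i\sigma_i\delta_{\beta_i},\qquad \eta:=(D\log Df+s)\circ h^{-1},
\end{equation}
and $\int\eta\,d\nu=0$.

Objects built in the same way from $g$ and $h\circ H^{-1}$ carry a tilde, and the prefix $\delta$ denotes the difference of two such objects, for example $\delta\nu=\wt\nu-\nu$. Since $H$ is a break-equivalence, $\wt\kappa=\kappa$. Hence the function
\[
\psi:=\wt\phi-\phi
\]
is continuous. Let $V$ bound the variations of $\phi$ and $\wt\phi$. We write $S_t\phi=\sum_{0\le j<t}\phi\circ R_\alpha^j$ and
\[
Z_{t',t}:=\sum_{t'\le j<t}e^{S_j\phi},\qquad Z_t:=Z_{0,t},\qquad m_{t',t}:=s\,Z_{t',t}\,\nu .
\]
Thus $m_{t',t}(E)=s\sum_{t'\le j<t}\nu(E+j\alpha)$.

Let $q_n$ be the denominators of $\alpha$ and $\theta_n:=\|q_n\alpha\|$. Recall that $\theta_n\ge2\theta_{n+2}$. If $J$ is an arc of length $\theta_n$, then the arcs $J+j\alpha$ are pairwise disjoint for $0\le j<q_{n+1}$, and they cover $\T$ for $0\le j<q_n+q_{n+1}$.

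The functions $\phi$ and $\wt\phi$ have zero Lebesgue mean, and the Denjoy--Koksma inequality \cite[Chapter~VI]{He} gives $|S_{q_n}\phi|\le V$. So two terms of $Z_t$ whose indices differ by $q_n$ agree up to a factor $e^V$. In particular,
\begin{equation}\label{eq:Z}
Z_{t+q_n}\le(1+e^V)Z_t\qquad\text{for }t\ge q_n .
\end{equation}

\begin{lemma}\label{lem:basic}
There are $C>0$ and $0<\lambda<1$, depending only on $V$, such that the following holds for every $\phi$-conformal probability measure $\nu$.
\begin{enumerate}[(i)]
\item If the arcs $J+j\alpha$, $0\le j<t$, cover no point more than twice, then $S_j\phi$ has variation at most $2V$ on $J$ for all $j\le t$.
\item If $|J|=\theta_n$ and $x\in J$, then $C^{-1}\le\nu(J)Z_{q_{n+1}}(x)\le C$.
\item Let $n\ge m$ and $|J|\le\theta_n$. If $|J'|=\theta_m$ and the closures of $J$ and $J'$ meet, then $\nu(J)\le C\lambda^{n-m}\nu(J')$. In particular,
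\[
\nu(J)\le C\lambda^n\qquad\text{and}\qquad\sum_{j<q_{m+1}}\nu(J+j\alpha)\le C\lambda^{n-m}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate. Disjointness and covering give $\int_JZ_{q_{n+1}}d\nu\le1\le\int_JZ_{q_n+q_{n+1}}d\nu$, so (ii) follows from (i) and \eqref{eq:Z}.

Adjacent arcs of length $\theta_n$ are translates of each other by $\pm q_n\alpha$, so their measures agree up to a factor $e^V$. Hence $\nu[x,x+\theta_{n-2})\ge(1+e^{-V})\,\nu[x,x+\theta_n)$. We iterate this at the left endpoint $x$ of $J$, and note that $[x,x+\theta_m)$ lies in the union of $J'$ and its two neighbours of the same length. This gives (iii).
\end{proof}

\subsection{Nonlinearity along Rokhlin towers}
The next statement holds for every irrational $\alpha$. It is proved in Appendix~\ref{sec:app}.

\begin{proposition}\label{prop:equi}
If $|J|\le\theta_n$ and $t\le q_{n+1}$, then
\[
\Big|\sum_{j<t}\int_{J+j\alpha}\eta\,d\nu\Big|\le Ce^{-c\sqrt n}.
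\]
\end{proposition}

A quantity attached to a level $n$ is \emph{negligible} if it is $O(e^{-c\sqrt n})$. We write $X\approx Y$ if $X-Y$ is negligible. By \eqref{eq:D} we have $a_n=O(n^{1/p})$, so multiplication by powers of $n$, or of partial quotients with indices $O(n)$, preserves negligibility.

A \emph{tower of level $n$} is a pair $(J,t)$ such that $|J|\le\theta_{n-2}$, $t\le q_{n+2}$, and the arcs $J+j\alpha$, $0\le j<t$, cover no point more than twice.

\begin{lemma}\label{lem:riccati}
Let $(J,t)$ be a tower of level $n$, let $x<y$ be points of $J$, and let $0\le t'<t$. Then
\begin{align}
S_t\phi(y)-S_t\phi(x)&\approx-m_{0,t}(x,y]+\sum_{j<t}\kappa\big((x,y]+j\alpha\big),\label{eq:phi}\\
S_t\psi(y)-S_t\psi(x)&\approx-\delta m_{0,t}(x,y],\label{eq:psi}\\
\log\frac{Z_{t',t}(y)}{Z_{t',t}(x)}&\approx-m_{0,t'}(x,y]-\tfrac12m_{t',t}(x,y]+\mathrm{jumps},\label{eq:ric}
\end{align}
where the last term is the sum of the jumps of $\log Z_{t',t}$ in $(x,y]$.
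\end{lemma}

\begin{proof}
For $j\le t$ put $\chi_j(y):=\sum_{l<j}\int_{(x,y]+l\alpha}\eta\,d\nu$. The tower can be cut into $O(n^C)$ towers of the kind considered in Proposition~\ref{prop:equi}. Hence $\chi_j\approx0$ uniformly. Now \eqref{eq:phi} and \eqref{eq:psi} follow from \eqref{eq:dphi}.

Let $Y_j:=e^{S_j\phi}$, $\widehat Y_j:=Y_je^{-\chi_j}$ and $\widehat Z:=\sum_{t'\le j<t}\widehat Y_j$. The continuous part of $d\log\widehat Y_j$ is $-m_{0,j}$. So the continuous part of $d\log\widehat Z$ is
\[
-m_{0,t'}-s\Big(\widehat Z^{-1}\sum_{t'\le l<j<t}Y_l\widehat Y_j\Big)\nu .
\]
Up to a factor $\approx1$, the bracket equals $\frac12\big(Z_{t',t}-Z_{t',t}^{-1}\sum_jY_j^2\big)$. The second term here is at most $\max_jY_j$, and by Lemma~\ref{lem:basic},
\[
\int_J\max_jY_j\,d\nu\le C\max_j\nu(J+j\alpha)\approx0 .
\]
Finally, $\log\widehat Z\approx\log Z_{t',t}$, and each of these functions has at most $2d$ jumps in $J$. This proves \eqref{eq:ric}.
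\end{proof}

\subsection{One-sided renormalization}\label{sec:ren}
We use the backward (Hirzebruch--Jung) continued fraction algorithm. Put $(u_{-1},\ell_{-1})=(0,1)$, $(u_0,\ell_0)=(1,\alpha)$ and
\[
b_k:=\lceil\ell_{k-1}/\ell_k\rceil,\qquad \ell_{k+1}:=b_k\ell_k-\ell_{k-1},\qquad u_{k+1}:=b_ku_k-u_{k-1}.
\]
Then $u_k\alpha\equiv\ell_k\pmod1$. Let
\[
B_k:=[0,\ell_{k-1}),\qquad W_k:=[0,\ell_{k-1}-\ell_k).
\]
By induction on $k$, the first return map of $R_\alpha$ to $B_k$ is $x\mapsto x+\ell_k\bmod\ell_{k-1}$. The return time $r_k$ equals $u_k$ on $W_k$ and $u_k-u_{k-1}$ on $B_k\setminus W_k$. The towers over these two intervals partition $\T$.

The pairs $(u_k,\ell_k)$, $k\ge0$, are the pairs $(q_n+jq_{n+1},\theta_n-j\theta_{n+1})$ with $n$ even and $0\le j<a_{n+2}$. For even $n$ we define $k(n)$ by $u_{k(n)}=q_n$, and we call such indices \emph{principal}. The \emph{level} of an index $k$ is the even number $n$ with $k(n)\le k<k(n+2)$. For $k=k(n)$ with $n\ge2$ we have
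\[
b_k=a_{n+1}+2,\qquad W_k=[0,\theta_{n-1}),\qquad \ell_k=\theta_n,\qquad u_k-u_{k-1}=q_{n-1}.
\]
For non-principal $k$ we have $b_k=2$.

A return to $B_{i+1}$ consists of at most $b_i$ returns to $B_i$. This gives the usual decomposition of orbit segments, as in \cite{MMY}.

\begin{remark}\label{rem:dec}
Let $J$ be an interval in $W_k$ or in $B_k\setminus W_k$, let $t\le r_k|_J$, and let $k_0\le k$. The first $t$ iterates of $J$ split into complete returns to the intervals $B_i$ with $k_0\le i\le k$, at most $b_i$ of them for each $i$, followed by fewer than $u_{k_0}$ further iterates. Each of these returns starts from a subinterval of $W_i$ or of $B_i\setminus W_i$.
\end{remark}

\section{From concavity to relative entropy}\label{sec:entropy}

For $x\in[0,1]$ and $y\in(0,1)$ let
\[
\kl(x|y):=x\log\frac xy+(1-x)\log\frac{1-x}{1-y}.
\]
We use the standard bounds $\kl(x|y)\ge2(x-y)^2$ and $\kl(x|y)\ge(\sqrt{1-x}-\sqrt{1-y})^2$.

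In this section $[z_0,z_1]$ is a compact interval and $F(z):=e^z/(1+e^z)$, so that $F'=F(1-F)$. We are given a measure $\xi$ on $[z_0,z_1]$ with
\[
d\xi\le2\,dz,
\]
a finite non-atomic measure $\wt\xi$, and a Borel function $\wt F$ with values in $[0,1]$. Put
\[
\xi_1:=F\xi,\quad \xi_2:=(1-F)\xi,\quad \wt\xi_1:=\wt F\wt\xi,\quad\wt\xi_2:=(1-\wt F)\wt\xi,
\]
and define
\[
G(z):=\delta\xi_1[z_0,z],\qquad \Gamma(z):=\delta\xi[z_0,z],\qquad F^*:=1-(1-F)e^{-G/2},
\]
\[
\mathcal I:=\int\kl(\wt F|F)\,d\wt\xi+\frac12\int G\,d(\delta\xi_2).
\]

\begin{lemma}\label{lem:identity}
We have $0<F^*<1$ and
\begin{equation}\label{eq:identity}
\mathcal I=\int\kl(\wt F|F^*)\,d\wt\xi+\int\kl(F|F^*)\,(2\,dz-d\xi)+\Omega(z_1,G(z_1)),
\end{equation}
where
\[
\Omega(z,y):=\int_0^y\log\frac{1-(1-F(z))e^{-v/2}}{F(z)}\,dv .
\]
All three terms on the right of \eqref{eq:identity} are non-negative.
\end{lemma}

\begin{proof}
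Since $G(z)\ge-2\int_{z_0}^zF\,dz=2\log\frac{1-F(z)}{1-F(z_0)}$, we have $F(z_0)\le F^*<1$. The integrand defining $\Omega$ has the sign of $v$, so $\Omega\ge0$.

From $\log\frac{1-F^*}{1-F}=-G/2$ we get
\begin{align*}
\mathcal I-\int\kl(\wt F|F^*)\,d\wt\xi&=\int\log\frac{F^*}F\,d\wt\xi_1-\frac12\int G\,d\xi_2\\
&=\int\log\frac{F^*}F\,dG-\int\kl(F|F^*)\,d\xi .
\end{align*}
Let $F_v:=1-(1-F)e^{-v/2}$. Then $\partial_zF_v=F(1-F_v)$ and $\partial_vF_v=(1-F_v)/2$, and therefore
\[
\partial_z\log\frac{F_v}F=\frac{F-F_v}{F_v}=-2\,\partial_v\kl(F|F_v).
\]
Hence $\partial_z\Omega=-2\kl(F|F_y)$, while $\partial_y\Omega=\log(F_y/F)$. The function $G$ is continuous, has bounded variation and vanishes at $z_0$. So the chain rule gives
\[
\int\log\frac{F^*}F\,dG=\Omega(z_1,G(z_1))+2\int\kl(F|F^*)\,dz .
\]
This proves \eqref{eq:identity}.
\end{proof}

The next lemma describes the situation when $\mathcal I$ is small. Put $E:=e^{G/2}$.

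\begin{lemma}\label{lem:local}
Assume that $|G|\le K$. Then, with constants depending only on $K$,
\begin{equation}\label{eq:end}
(1-F(z_1))\,G(z_1)^2=O(\mathcal I).
\end{equation}
Moreover, if $z<z'$ satisfy $(\xi+\wt\xi)[z,z']\le K$ and $F(z')\le KF(z)$, then
\begin{equation}\label{eq:local}
(E-1+F)(z')=e^{(\Gamma(z')-\Gamma(z))/2}\,\frac{F(z')}{F(z)}\,(E-1+F)(z)+O(\sqrt{\mathcal I}).
\end{equation}
\end{lemma}

\begin{proof}
The bound \eqref{eq:end} follows from $|\log(F_v/F)|\ge|F_v-F|=(1-F)|1-e^{-v/2}|$.

Let $X:=(E-1+F)/F=EF^*/F$, so that $X-E=(E-1)(1-F)/F$. Using $dG=(\wt F-F^*)\,d\wt\xi+F^*d\wt\xi-F\,d\xi$, we compute
\begin{align*}
dX&=\frac E{2F}\,dG-(X-E)\,dz\\
&=\frac X2\,d\Gamma+\frac E{2F}(\wt F-F^*)\,d\wt\xi-\frac{(E-1)(1-F)}{2F}\,(2\,dz-d\xi).
\end{align*}
We integrate $d(Xe^{-\Gamma/2})$ from $z$ to $z'$ and multiply by $F(z')e^{\Gamma(z')/2}$. This gives \eqref{eq:local} with an error bounded by a constant times
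\[
\int_z^{z'}|\wt F-F^*|\,d\wt\xi+\int_z^{z'}(1-F)|G|\,(2\,dz-d\xi).
\]
Both integrals are $O(\sqrt{\mathcal I})$, by \eqref{eq:identity} and the Cauchy--Schwarz inequality. For the second one we use that $\kl(F|F^*)\ge(1-F)(1-e^{-G/4})^2$, and that $\int_z^{z'}(1-F)\,dz=\log\frac{F(z')}{F(z)}\le\log K$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Suppose that $s>0$. On $B_k$ consider the measure $\mu_k:=sZ_{r_k}\nu$. It has total mass $s$, because the towers over $B_k$ partition $\T$. We measure the distance between the renormalizations of $f$ and $g$ by
\[
N_k:=|w_k|+|w_{k-1}|+\sup|G_k|,
\]
where
\[
w_k:=S_{u_k}\psi(0),\qquad G_k(x):=\delta\mu_k[0,x)\quad(0\le x\le\ell_{k-1}).
\]
The function $G_k$ vanishes at $0$ and at $\ell_{k-1}$, and $S_{u_k-u_{k-1}}\psi(\ell_{k-1})=w_k-w_{k-1}$. So \eqref{eq:psi} gives
\begin{equation}\label{eq:special}
S_{r_k}\psi\approx\begin{cases}w_k-G_k&\text{on }W_k,\\ w_k-w_{k-1}-G_k&\text{on }B_k\setminus W_k.\end{cases}
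\end{equation}
Here and below, negligibility refers to the level of $k$. The \emph{flux} is
\[
Q_k:=\int_{B_k}\rho_k\,d(\delta\mu_k)-w_{k-1}(w_k-w_{k-1}),\qquad\text{where}\quad\rho_k:=\log\frac{\wt Z_{r_k}}{Z_{r_k}} .
\]

In \eqref{eq:Dk} below we define numbers $D_k\ge0$ with the following three properties. All levels are assumed to be large.

\begin{proposition}\label{prop:mono}
The inequality $Q_k-Q_{k+1}\ge D_k$ holds up to a negligible error.
\end{proposition}

\begin{proposition}\label{prop:coer}
Let $n$ and $L$ be even, $4\le L\le n$, and put $P:=L\max_{n\le i\le n+L+2}a_i$. For $k(n)\le k\le k(n+2)$, up to a negligible error,
\[
N_k\le CP^C\Big(\sum_{i=k(n)}^{k(n+L)}D_i\Big)^{1/2}+Ce^{-cL}.
\]
\end{proposition}

\begin{proposition}\label{prop:flux}
For every $A$ there is $C_A$ with the following property. If $n$ and $L\le n/2$ are even and $a_n\le A$, then $|Q_{k(n)}|\le C_A$ and, up to a negligible error,
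\[
|Q_{k(n)}|\le C_A\Big(\sum_{k=k(n-L)}^{k(n)}b_kN_k+\lambda^L\Big)^2 .
\]
\end{proposition}

We first explain how these statements imply the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The main task is to show that
\begin{equation}\label{eq:bounded}
\sup_{t\ge0}|S_t\psi(0)|<\infty .
\end{equation}

\smallskip\noindent\textbf{The case $s=0$.}
By \eqref{eq:psi}, $S_{q_n}\psi$ has negligible oscillation on $[0,\theta_{n-1})$. For $j<q_{n-1}+q_n$ and any $x$, the same formula gives
\[
S_{q_n}\psi(x+j\alpha)-S_{q_n}\psi(x)=S_j\psi(x+q_n\alpha)-S_j\psi(x)\approx0 .
\]
So $S_{q_n}\psi$ has negligible oscillation on $\T$. As its mean is zero, $\sum_na_{n+1}\|S_{q_n}\psi\|_\infty<\infty$. Writing $t=\sum t_nq_n$ with $0\le t_n\le a_{n+1}$, we obtain \eqref{eq:bounded}.

\smallskip\noindent\textbf{The case $s>0$.}
By \eqref{eq:D}, the number of $i\le3N$ with $a_i>x$ is at most $CNx^{-p}$. Fix $A$ such that for $x=A$ this bound is less than $N/8$. Then there are infinitely many even $n$ with $a_n\le A$, and $Q_{k(n)}$ is bounded along them. The errors in Proposition~\ref{prop:mono} are summable. Hence the tails
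\[
T_n:=\sum_{k\ge k(n)}D_k
\]
are finite.

Let $0<\gamma<1/4$ be a small constant. For large $N$ put $L:=2\lfloor N^\gamma\rfloor$. Among the even $n\in[N,2N]$, all but $N/8+O(N/L)$ satisfy
\[
a_n\le A\qquad\text{and}\qquad a_i\le L^{2/p}\quad\text{for }|i-n|\le L+2 .
\]
So we can choose such numbers $n_1<\dots<n_M$ with $n_{j+1}-n_j>2L$ and $M\ge cN/L$. Put $t_j:=T_{n_j-L}$. We combine Proposition~\ref{prop:flux} at the level $n_j$ with Proposition~\ref{prop:coer} at the levels $n_j-L,\dots,n_j-2$. For $j<M$ this gives $|Q_{k(n_j)}|\le L^C(t_j-t_{j+1}+e^{-cL})$, where $C$ does not depend on $\gamma$. We fix $\gamma$ so small that
\begin{equation}\label{eq:hole}
|Q_{k(n_j)}|\le N^{1/4}(t_j-t_{j+1})+e^{-cL}.
\end{equation}

For some $j$ we have $t_j-t_{j+1}\le CL/N$. So \eqref{eq:hole} shows that $\liminf_k|Q_k|=0$. Summing Proposition~\ref{prop:mono} from $k(n)$ onwards, we conclude that $T_n\le Q_{k(n)}+Ce^{-c\sqrt n}$ for all large even $n$. Since $t_{j+1}\le T_{n_j}$, it follows from \eqref{eq:hole} that
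\[
t_{j+1}\le\Big(1-\frac1{1+N^{1/4}}\Big)t_j+Ce^{-cL}.
\]
After $M-1\ge c\sqrt N$ steps we obtain $T_{2N}\le t_M\le Ce^{-cN^\gamma}$.

Now apply Proposition~\ref{prop:coer} at an arbitrary large even level $n$, with $L=2\lfloor n^\gamma\rfloor$. Here $P=O(n^C)$, so
\[
N_k\le Ce^{-cn^\gamma}\qquad\text{for }k(n)\le k\le k(n+2).
\]
By \eqref{eq:special}, the series $\sum_kb_k\sup_{B_k}|S_{r_k}\psi|$ converges. By Remark~\ref{rem:dec} with $k_0=0$, its sum bounds every $|S_t\psi(0)|$. This proves \eqref{eq:bounded}.

\smallskip\noindent\textbf{Conclusion.}
We finish as in \cite[Appendix~A]{BFKT}. The function $\psi$ is continuous and $R_\alpha$ is minimal. So by \eqref{eq:bounded} and the Gottschalk--Hedlund theorem \cite{GH}, there is a continuous $v$ with $\psi=v\circ R_\alpha-v$. We normalize it so that $\widehat\nu:=e^v\nu$ is a probability measure. Then $\widehat\nu$ is $\wt\phi$-conformal.

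By Lemma~\ref{lem:basic}(ii), any two $\wt\phi$-conformal probability measures are uniformly comparable on all arcs of length $\theta_n$. By (iii) they have no atoms, so each dominates a positive multiple of the other. Let $c_0$ be the largest number with $\widehat\nu\ge c_0\wt\nu$. If $c_0<1$, then $(\widehat\nu-c_0\wt\nu)/(1-c_0)$ is a $\wt\phi$-conformal probability measure, and so it dominates a positive multiple of $\wt\nu$. This contradicts maximality. Hence $\wt\nu=e^v\nu$, and for every arc $J$,
\[
|H(J)|=\wt\nu(h(J))=\int_Je^{v\circ h}\,dx .
\]
Thus $H$ is a $C^1$ diffeomorphism with $DH=e^{v\circ h}$.
\end{proof}

\section{Monotonicity of the flux -- proof of Proposition~\ref{prop:mono}}\label{sec:mono}

Fix $k$ and write $u=u_k$, $\ell=\ell_k$, $b=b_k$ and $W=W_k$. The \emph{cut points} are
\[
x_j:=\ell_{k-1}-(b-j)\ell,\qquad 1\le j\le b .
\]
Thus $W_{k+1}=[0,x_1)$, $W=[0,x_{b-1})$ and $B_k=[0,x_b)$.

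For $x\in B_k$ let $\tau(x)\ge1$ be the first time at which the orbit of $x$ enters $B_{k+1}=[0,\ell)$. Then
\[
\tau=r_{k+1}\ \text{ on }B_{k+1},\qquad \tau=u+\tau(\cdot+\ell)\ \text{ on }W,\qquad \tau=r_k\ \text{ on }B_k\setminus W.
\]
The function $\tau$ is constant between cut points, and it drops by $u$ at each of $x_1,\dots,x_{b-1}$. If $J\subset B_k$ is an interval of length at most $\ell$, then the points $x+j\alpha$ with $x\in J$ and $0\le j<\tau(x)$ are all distinct, since different $x$ lie on different orbit segments of the return to $B_{k+1}$.

Consider the measure $\xi:=sZ_\tau\nu$ on $B_k$, and put $\Gamma(x):=\delta\xi[0,x)$. On $W$ we split $\xi=\xi_1+\xi_2$, where
\[
\xi_1:=F\xi=\mu_k|_W,\qquad F:=Z_u/Z_\tau,\qquad\xi_2(E)=\xi(E+\ell).
\]
Since $\xi=\mu_{k+1}$ on $B_{k+1}$, we have $\Gamma(\ell)=0$, and therefore
\begin{equation}\label{eq:Gamma}
\begin{gathered}
\Gamma=G_{k+1}\ \text{ on }[0,\ell],\qquad G_k=\Gamma-\Gamma(\cdot+\ell)\ \text{ on }[0,x_{b-1}],\\
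G_k=\Gamma-\Gamma(x_b)\ \text{ on }[x_{b-1},x_b].
\end{gathered}
\end{equation}

The next lemma is where the hypothesis \eqref{eq:sign} enters.

\begin{lemma}\label{lem:concave}
On $W$, the function $z:=\log\frac F{1-F}$ has only positive jumps, and
\[
z(x)\approx z^0(x):=z(0)+\tfrac12\xi[0,x]+(\text{sum of the jumps of $z$ in }(0,x]).
\]
Moreover, $F(y)\le CF(x)$ for all $x<y\le x+\ell$ in $W$.
\end{lemma}

\begin{proof}
We have $z=\log Z_{0,u}-\log Z_{u,\tau}$. So the approximation follows from \eqref{eq:ric}, applied on each interval where $\tau$ is constant.

For $x\neq0$, the points $x+j\alpha$ with $0\le j<\tau(x)$ are different from $0$. Any break among them therefore has a negative jump. When $x$ crosses such a position from left to right, all terms $e^{S_i\phi}$ with $i>j$ are multiplied by the same factor smaller than $1$. This cannot decrease $Z_{0,u}/Z_{u,\tau}$. At a cut point some terms are, in addition, removed from $Z_{u,\tau}$, which increases the ratio.

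For the last claim, Lemma~\ref{lem:basic}(i) shows that $Z_u$ and $Z_{\tau(y)}$ vary by a bounded factor on $[x,y]$. If $\tau(x)\neq\tau(y)$, then $b\ge3$, so $u$ is a denominator of $\alpha$, and $\tau(x)=\tau(y)+u$. In that case $Z_{\tau(x)}\le CZ_{\tau(y)}$ by \eqref{eq:Z}.
\end{proof}

The function $z^0$ is strictly increasing. We use it to transport $\xi$, $\wt\xi$ and $\wt F$ to the interval $[z^0(0),z^0(x_{b-1}-)]$. The image of $\xi$ is twice Lebesgue measure on the complement of the gaps left by the jumps. So we are in the setting of Section~\ref{sec:entropy}. Let $\mathcal I_k\ge0$ be the corresponding value of $\mathcal I$, and define
\begin{equation}\label{eq:Dk}
D_k:=\mathcal I_k+(w_k-w_{k-1})^2+(b_k-2)\,w_k^2 .
\end{equation}

In Section~\ref{sec:entropy} the role of $F$ is played by $e^{z^0}/(1+e^{z^0})$, whose ratio to our $F$ is $\approx1$. Also $|\partial_z\kl(\wt F|F(z))|\le1$, and $\xi$ and $\wt\xi$ have mass at most $bs$. Hence the function $G$ of that section is $\approx G_k$, and
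\[
\mathcal I_k\approx\int_W\kl(\wt F|F)\,d\wt\xi+\frac12\int_WG_k\,d(\delta\xi_2).
\]
Exchanging $f$ and $g$ gives a second non-negative number $\wt{\mathcal I}_k$, and leaves the last integral unchanged. Adding the two expressions, we get
\begin{equation}\label{eq:sym}
\mathcal I_k+\wt{\mathcal I}_k\approx\int_W\log\frac{\wt F}F\,d(\delta\xi_1)+\int_W\Big(\log\frac{1-\wt F}{1-F}+G_k\Big)\,d(\delta\xi_2).
\end{equation}

We now show that this expression telescopes. Let $\rho:=\log(\wt Z_\tau/Z_\tau)$ on $B_k$. On $W$ we have
\[
\log\frac{\wt F}F=\rho_k-\rho,\qquad\log\frac{1-\wt F}{1-F}=S_u\psi+\rho(\cdot+\ell)-\rho ,
\]
and $S_u\psi+G_k\approx w_k$ by \eqref{eq:special}. Moreover $\delta\xi_2(W)=\Gamma(x_b)$. So the right side of \eqref{eq:sym} is, up to a negligible error,
\[
\int_W\rho_k\,d(\delta\mu_k)+\int_{W+\ell}\rho\,d(\delta\xi)-\int_W\rho\,d(\delta\xi)+w_k\Gamma(x_b).
\]
The interval $B_k$ is the disjoint union of $B_{k+1}$ and $W+\ell$. On $B_k\setminus W$ we have $(\rho,\delta\xi)=(\rho_k,\delta\mu_k)$, and on $B_{k+1}$ we have $(\rho,\delta\xi)=(\rho_{k+1},\delta\mu_{k+1})$. Hence
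\begin{equation}\label{eq:tele}
\mathcal I_k+\wt{\mathcal I}_k\approx\int_{B_k}\rho_k\,d(\delta\mu_k)-\int_{B_{k+1}}\rho_{k+1}\,d(\delta\mu_{k+1})+w_k\Gamma(x_b).
\end{equation}

It remains to compute $\Gamma(x_b)=\delta\xi[\ell,x_b)$. Consider the function $\Psi:=S_\tau\psi$ on $[\ell,x_b)$. Between cut points its increments are $\approx-\delta\xi$, by \eqref{eq:psi}. At each of the $b-2$ cut points $x_2,\dots,x_{b-1}$ we have $x_j+\tau(x_j)\alpha\equiv0$, so $\Psi$ drops by $S_u\psi(0)=w_k$. At the two ends,
\[
\Psi(\ell)=S_{u_{k+1}-u_k}\psi(u_k\alpha)=w_{k+1}-w_k,\qquad\Psi(x_b-)=w_k-w_{k-1}.
\]
Therefore
\begin{equation}\label{eq:rec}
\Gamma(x_b)\approx w_{k+1}+w_{k-1}-b_kw_k .
\end{equation}
Since $w_k=O(n^C)$ at level $n$, we may insert this in \eqref{eq:tele}. Rearranging, we obtain
\[
Q_k-Q_{k+1}\approx\mathcal I_k+\wt{\mathcal I}_k+(w_k-w_{k-1})^2+(b_k-2)w_k^2=D_k+\wt{\mathcal I}_k .
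\]
This proves Proposition~\ref{prop:mono}.\qed

\section{Large partial quotients -- proof of Proposition~\ref{prop:coer}}\label{sec:coer}

Fix $n$ and $L$. Let $\Delta$ be the sum of $\big(\sum_{i=k(n)}^{k(n+L)}D_i\big)^{1/2}$ and of a negligible term, chosen large enough to absorb the negligible errors below. We call a quantity \emph{small} if its absolute value is at most $CP^C\Delta$. A sum of $O(P^C)$ small terms is small.

We consider indices $k(n)\le k<k(n+L)$ and keep the notation of Section~\ref{sec:mono}, with $E:=e^{G_k/2}$. By Lemma~\ref{lem:concave}, formula \eqref{eq:local} applies to points $x<y\le x+\ell$ of $W$ and gives
\begin{equation}\label{eq:R}
(E-1+F)(y)=e^{(\Gamma(y)-\Gamma(x))/2}\,\frac{F(y)}{F(x)}\,(E-1+F)(x)+O(\Delta).
\end{equation}
Either point may be replaced by a left limit, and this includes the right endpoint of $W$.

\smallskip\noindent\textbf{Step 1: the numbers $w_k$.}
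By \eqref{eq:Dk}, we have $|w_k|\le\Delta$ at principal indices and $|w_k-w_{k-1}|\le\Delta$ at all indices. So $w_k$ is small for $k(n)-1\le k\le k(n+L)$. By \eqref{eq:rec}, $\Gamma(x_b)$ is small too.

\smallskip\noindent\textbf{Step 2: the cut points.}
We claim that all values $G_k(x_j)$ and $\Gamma(x_j)$ are small. Put $e_k:=\delta\mu_k(W_k)=G_k(x_{b-1})$. By \eqref{eq:Gamma},
\begin{equation}\label{eq:cuts}
\Gamma(x_1)=e_{k+1},\qquad\Gamma(x_{j+1})=\Gamma(x_j)-G_k(x_j)\quad(1\le j<b).
\end{equation}

Let $k=k(m)$ be principal. At the right endpoint of $W_{k+1}$, the function $F$ of index $k+1$ is the share of the first $q_m+q_{m+1}$ terms in $Z_{q_m+2q_{m+1}}$. The sum of these terms is at most $(1+e^V)Z_{q_{m+1}}$ by \eqref{eq:Z}. The sum of the remaining ones is at least $e^{-2V}Z_{q_{m+1}}$. So $1-F\ge c$ at this point, and \eqref{eq:end} gives $e_{k+1}=O(\Delta)$.

If $k$ is not principal, then $b=2$ and \eqref{eq:cuts} reads $e_{k+1}=e_k+\Gamma(x_b)$. Starting from the preceding principal index, we see that all $e_{k+1}$ are small. This proves the claim for non-principal $k$.

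For principal $k$, we know from \eqref{eq:cuts} that the sum $\sum_{j<b}G_k(x_j)$ is small, and we must exclude cancellation in it. Put $Y_j:=E(x_j)-1$. We apply \eqref{eq:R} between $x_j-$ and $x_{j+1}-$, where $\Gamma$ changes by $-G_k(x_j)$. For $1\le j\le b-2$ this gives
\[
Y_{j+1}=\varrho_jY_j+O(\Delta),
\]
with
\[
\varrho_j:=\frac{F(x_{j+1}-)\,(1-F(x_j-))}{F(x_j-)\,E(x_j)}=\frac{Z_u(x_{j+1}-)}{Z_u(x_j-)}\exp\Big(S_u\phi(x_j-)-\frac12G_k(x_j)\Big).
\]
By Lemma~\ref{lem:basic}(i), $Z_u$ varies by a bounded factor on $W$. By \eqref{eq:phi}, the function $S_u\phi-\frac12G_k$ differs negligibly on $W$ from
\[
\mathrm{const}-\tfrac12(\mu_k+\wt\mu_k)[0,x)+(\text{a sum of negative jumps}),
\]
which is non-increasing. Hence the sequence $\Pi_j:=\prod_{i<j}\varrho_i$ lies within a bounded factor of a log-concave sequence. Let $j_0$ be a point where the latter is maximal. Then $\Pi_j\le C\,\Pi_i$ whenever $i$ lies between $j$ and $j_0$, inclusive. Solving the recursion outwards from $j_0$ in both directions, we get
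\[
Y_j=\frac{\Pi_j}{\Pi_{j_0}}\,Y_{j_0}+O(b\Delta).
\]
Since $|G_k|\le s$, each $G_k(x_j)$ equals $Y_j$ times a positive factor bounded away from $0$ and $\infty$. It follows that
\[
c\,|Y_{j_0}|\le\Big|\sum_{j<b}G_k(x_j)\Big|+O(b^2\Delta).
\]
So $Y_{j_0}$ is small, and hence so are all $Y_j$. Together with \eqref{eq:cuts}, this proves the claim.

\smallskip\noindent\textbf{Step 3: one renormalization step.}
We may assume that the bounds of Step~2 are at most $1$, since otherwise the proposition follows from Step~1 and $|G_k|\le s$. Then $|\Gamma|\le s+1$ on $B_k$.

Let $x\in W$. We apply \eqref{eq:R} between $x$ and the left limit at the last cut point not exceeding $x$, or between $0$ and $x$ if there is no such cut point. By Step~2,
\[
G_k(x)=2\log\big(1-F(x)+F(x)e^{\Gamma(x)/2}\big)+\text{small}.
\]
By the mean value theorem, the main term equals $\vartheta\,\Gamma(x)$, where
\[
\vartheta=\frac{Fe^v}{1-F+Fe^v}\qquad\text{for some }|v|\le s+1 .
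\]
There is $\omega>0$, depending only on $s$, such that $\vartheta\le F^\omega$ and $1-\vartheta\le(1-F)^\omega$. Indeed, the ratio $\log\vartheta/\log F$ is positive and continuous for $0<F<1$, and it has positive limits at $0$ and $1$, uniformly in $v$. The second inequality is symmetric. Using \eqref{eq:Gamma}, we conclude that
\begin{align*}
|G_k(x)|&\le F(x)^\omega\,|\Gamma(x)|+\text{small},\\
|\Gamma(x+\ell)|&\le(1-F(x))^\omega\,|\Gamma(x)|+\text{small}.
\end{align*}
On $B_k\setminus W$ we have $G_k=\Gamma+\text{small}$, and there we set $F:=1$.

Now write $x\in B_k$ as $x=x'+j\ell$ with $x'\in B_{k+1}$. The inequalities above give
\begin{equation}\label{eq:step}
|G_k(x)|\le\pi_k(x)^\omega\,|G_{k+1}(x')|+\text{small},
\end{equation}
where
\[
\pi_k(x):=F(x)\prod_{i<j}\big(1-F(x'+i\ell)\big).
\]
The number $\pi_k(x)$ is the share, in the sum $Z_{r_{k+1}}(x')$, of the $r_k(x)$ consecutive terms which start when the orbit of $x'$ reaches $x$.

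\smallskip\noindent\textbf{Step 4: iteration.}
Let $k(n)\le k\le k(n+2)$, and iterate \eqref{eq:step} up to the index $k(n+L)$. We get
\[
|G_k(x)|\le s\,\pi^\omega+\text{small}.
\]
Here $\pi$ is the share of at most $q_{n+2}$ consecutive terms in a sum $Z_{q_m}(x'')$, with $m\in\{n+L-1,n+L\}$. Let $J:=[x'',x''+\theta_{m-1})$. By Lemma~\ref{lem:basic}(i) and (ii), $\pi$ is at most a constant times the total measure of the corresponding translates of $J$. By Lemma~\ref{lem:basic}(iii), this is $O(\lambda^L)$. Together with Step~1, this proves Proposition~\ref{prop:coer}.\qed

\section{The size of the flux -- proof of Proposition~\ref{prop:flux}}\label{sec:flux}

Let $k=k(n)$ and $B:=B_k$. In this section constants may depend on $A$. The pair $(B,q_n)$ is a tower of level $n$. Put
\[
\mathcal G:=\sup\big\{|\delta m_{0,t}(J)|:\ J\subset B\text{ an interval},\ t\le q_n\big\}\le2s .
\]
We will show that
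\begin{equation}\label{eq:quad}
\int_B\rho_k\,d(\delta\mu_k)=O(\mathcal G^2)+\text{negligible}.
\end{equation}

Let $x\in B$ and $t\in\{q_{n-1},q_n\}$. Since $m_{j,j+1}=se^{S_j\phi}\nu$, we have
\begin{equation}\label{eq:avg}
s\,\nu(B)Z_t(x)=\sum_{j<t}\int_Be^{S_j\phi(x)-S_j\phi(y)}\,dm_{j,j+1}(y).
\end{equation}
By \eqref{eq:phi}, the exponent differs negligibly from
\[
M(y,j):=\sum_{i<j}(s\nu-\kappa)\big((x,y]+i\alpha\big),
\]
where for $y<x$ we use $(y,x]$ and change the sign. Clearly $\wt M-M=O(\mathcal G)$.

As a function on $B\times\{0,\dots,t-1\}$, $M$ is an integral of indicators of sets of the form $J\times\{i,\dots,t-1\}$, with $J$ an interval, against a signed measure of bounded total variation. This family of sets is closed under intersection. Expanding the exponential in a power series, we see that $e^M$ has a representation of the same kind. Consequently,
\[
\sum_{j<t}\int_Be^{M(y,j)}\,d(\delta m_{j,j+1})(y)=O(\mathcal G).
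\]
Subtracting \eqref{eq:avg} from its analogue for $g$, we obtain
\[
\wt\nu(B)\wt Z_t(x)-\nu(B)Z_t(x)=O(\mathcal G)+\text{negligible}.
\]
Both products are bounded away from $0$ and $\infty$. For $t=q_n$ this follows from Lemma~\ref{lem:basic}. For $t=q_{n-1}$ it then follows from \eqref{eq:Z} and $a_n\le A$. Hence
\[
\rho':=\rho_k+\log\frac{\wt\nu(B)}{\nu(B)}=O(\mathcal G)+\text{negligible}\qquad\text{on }B .
\]

By \eqref{eq:ric}, applied to $f$ and to $g$ on each of the intervals $W_k$ and $B\setminus W_k$, we have $\rho'\approx-\frac12G_k+\zeta$, where $\zeta$ is a step function with at most $2d+2$ pieces. Since $\sup|G_k|\le2\mathcal G$, the values of $\zeta$ are also $O(\mathcal G)$, up to a negligible error. The measure $\delta\mu_k=dG_k$ has total mass zero, and $\int_BG_k\,dG_k=0$. Therefore
\[
\int_B\rho_k\,d(\delta\mu_k)=\int_B\rho'\,dG_k\approx\int_B\zeta\,dG_k ,
\]
which proves \eqref{eq:quad}.

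The numbers $w_k$ and $w_{k-1}$ are bounded, by the Denjoy--Koksma inequality and because $u_{k-1}=q_n-q_{n-1}$. So \eqref{eq:quad} gives $|Q_k|\le C_A$. It also gives $|Q_k|\le C_A(\mathcal G+N_k)^2$, up to a negligible error.

It remains to estimate $\mathcal G$. Suppose first that $J$ lies in $W_k$ or in $B\setminus W_k$, and that $t\le r_k|_J$. We use Remark~\ref{rem:dec} with $k_0=k(n-L)$. A complete return to $B_i$ contributes at most $2\sup|G_i|$ to $|\delta m_{0,t}(J)|$. The fewer than $q_{n-L}$ remaining iterates contribute $O(\lambda^L)$, by Lemma~\ref{lem:basic}(iii).

The general case reduces to this one. We split $J$ at the endpoint of $W_k$, and use that $(B\setminus W_k)+q_{n-1}\alpha=[0,\theta_n)\subset W_k$. Thus
\[
\mathcal G\le C\sum_{i=k(n-L)}^{k(n)}b_iN_i+C\lambda^L ,
\]
which completes the proof of Proposition~\ref{prop:flux}.\qed

\appendix
\section{On the equidistribution of the nonlinearity}\label{sec:app}

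\begin{proof}[Proof of Proposition~\ref{prop:equi}]
Let $U$ be the disjoint union of the arcs $J+j\alpha$, $0\le j<t$, and put $\chi:=\mathbf 1_U-\nu(U)$. As $\int\eta\,d\nu=0$, we need to estimate $\int\chi\eta\,d\nu$.

Let $\mathcal P_m$ be the partition of $\T$ by the points $j\alpha$, $0\le j<q_m+q_{m+1}$. These partitions are nested, and the atoms of $\mathcal P_m$ have length $\theta_m$ or $\theta_{m+1}$. Let $\mathbb E_m$ be the conditional expectation on $\mathcal P_m$ with respect to $\nu$, and put $\epsilon_m:=-\min\mathbb E_m\chi\in[0,1]$. We claim that
\begin{equation}\label{eq:doeblin}
\epsilon_m\le(1-c)\,\epsilon_{m+L}+C\lambda^L\qquad\text{if }L\ge2\text{ and }m+L\le n .
\end{equation}

Write $\epsilon=\epsilon_{m+L}$ and $\chi^\flat:=\mathbb E_{m+L}\chi+\epsilon$. Then $\chi^\flat\ge0$ and $\int\chi^\flat d\nu=\epsilon$. Take $I\in\mathcal P_m$, of length $\theta_l$, and put
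\[
t_0:=q_l+q_{l+1},\qquad \Lambda:=\sum_{i<t_0}\mathbf 1_{I+i\alpha}.
\]
We have $1\le\Lambda\le2$, and
\begin{align*}
\epsilon\le\int\Lambda\chi^\flat\,d\nu&=\int\Lambda(\chi+\epsilon)\,d\nu+O(\lambda^L)\\
&=\int_IZ_{t_0}(\chi+\epsilon)\,d\nu+O(\lambda^L)\\
&=\int_IZ_{t_0}\chi^\flat\,d\nu+O(\lambda^L).
\end{align*}
The three equalities are justified by Lemma~\ref{lem:basic} as follows.
\begin{itemize}
\item The function $\Lambda$ is constant on every atom of $\mathcal P_{m+L}$ which contains no endpoint of an arc $I+i\alpha$. The remaining atoms have total measure $O(\lambda^L)$.
\item For $i<t_0$, we can have $\chi(y)\neq\chi(y-i\alpha)$ only if $y$ lies in one of the first $t_0$ translates of $J$ or of $J+t\alpha$. These have total measure $O(\lambda^{n-m})$.
\item On $I$, the supremum and the variation of $Z_{t_0}$ are $O(1/\nu(I))$, and each atom of $\mathcal P_{m+L}$ in $I$ has measure $O(\lambda^L\nu(I))$.
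\end{itemize}
Since $\chi^\flat\ge0$, the last integral is at most $C$ times the mean of $\chi^\flat$ on $I$, which equals $\mathbb E_m\chi|_I+\epsilon$. Hence $\mathbb E_m\chi|_I\ge-(1-C^{-1})\epsilon-O(\lambda^L)$, and \eqref{eq:doeblin} follows.

We take $L=\lfloor\sqrt n\rfloor$ and iterate \eqref{eq:doeblin} down to $m=\lfloor n/2\rfloor$. This gives $\epsilon_m\le Ce^{-c\sqrt n}$. As $\chi$ has mean zero, $\|\mathbb E_m\chi\|_{L^1(\nu)}\le2\epsilon_m$.

Finally, $D\log Df$ is H\"older continuous between break points, and $h^{-1}$ sends each atom of $\mathcal P_m$ to an arc of length $O(\lambda^m)$. So $\|\eta-\mathbb E_m\eta\|_{L^1(\nu)}\le Ce^{-cn}$. Therefore
\[
\Big|\int\chi\eta\,d\nu\Big|\le\|\eta\|_\infty\|\mathbb E_m\chi\|_{L^1(\nu)}+\|\eta-\mathbb E_m\eta\|_{L^1(\nu)}\le Ce^{-c\sqrt n}.\qedhere
\]
\end{proof}

\end{document}
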